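# Order and membership for matrix groups over all finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas polynomial-time algorithm, with oracles for factoring and discrete logarithms, that computes the order and composition factors of any matrix group over any finite field and tests membership constructively. Earlier algorithms required odd characteristic or excluded four families of composition factors. Consequently, matrix group membership lies in BQP and in NP ∩ coNP. The main tool is an elementary algorithm for inverting polynomial maps twisted by a square root of the Frobenius map.

## 1. Introduction

Let $G=\langle X\rangle\le \mathrm{GL}_d(\mathbb F)$, where $\mathbb F$ is a finite field. The basic problems, studied since Babai and Szemerédi [BS], are to compute $|G|$, to decide whether a matrix lies in $G$, and if so to write it as a straight-line program (SLP) in $X$. For $d=1$ these include the discrete logarithm problem. One therefore allows *number theory oracles*, which factor integers and compute discrete logarithms in finite fields.

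### Previous results

Let $\mathcal E$ be the class of simple groups in the families
$$
{}^2B_2(2^{2m+1}),\qquad {}^2G_2(3^{2m+1}),\qquad {}^2F_4(2^{2m+1}),\qquad {}^3D_4(2^f),
$$
including ${}^2G_2(3)'$ and ${}^2F_4(2)'$. With number theory oracles, the best general results are these.

- Babai, Beals and Seress [BBS] solve the basic problems in randomized polynomial time in **odd characteristic**.
- Holt, Leedham-Green and O'Brien [HLO] give a Las Vegas polynomial-time algorithm for groups with **no composition factor in $\mathcal E$**.

Within $\mathcal E$, polynomial-time constructive recognition is known for the natural representations of ${}^2B_2(q)$ and ${}^2G_2(q)$ [BrB1, Bä2]. The algorithms in [Bä1] for other representations and for ${}^2F_4(q)$ rest on conjectures. The proved bound for arbitrary representations of ${}^2B_2(q)$ is $O(q\log^6q)$ group operations [BrB2]. For ${}^3D_4(q)$ with $q$ even, [LO] gives an $O(q)$ algorithm. Both bounds are exponential in $\log q$.

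A second obstacle is that Las Vegas algorithms verify their answers by short presentations, and none has been published for ${}^2G_2(q)$. An unpublished 60-page construction by Hulpke, Kassabov, Seress and Wilson is reported in [LNT]. We do not use it.

### New results

**Theorem 1.** There is a Las Vegas polynomial-time algorithm with number theory oracles which, given any finite field $\mathbb F$ and any $X\subseteq\mathrm{GL}_d(\mathbb F)$, computes the order and composition factors of $\langle X\rangle$, decides membership in $\langle X\rangle$, and writes members as SLPs in $X$.

In characteristic 2 this is new even if errors are allowed. In characteristic 3 it removes the possibility of error for groups with Ree composition factors.

**Corollary.** For matrix groups over finite fields, order and constructive membership can be computed in quantum polynomial time. Membership and order verification lie in NP ∩ coNP.

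The previous unconditional bound for non-membership was AM [B92]. The NP ∩ coNP statement would also follow from [BS] and the unpublished presentations just mentioned.

The main step is constructive recognition of the four families in every representation. Throughout, $q_0$ is a sufficiently large absolute constant. By restricting scalars, we assume that $\mathbb F=\mathbb F_\ell$ with $\ell$ prime.

**Theorem 2.** Let $G=\langle X\rangle\le\mathrm{GL}_d(\mathbb F_\ell)$ be perfect, with solvable radical $\mathrm{Rad}(G)$. Suppose that $G/\mathrm{Rad}(G)$ is isomorphic to a given $S\in\mathcal E$ with parameter $q>\max(q_0,d^2)$. A Las Vegas polynomial-time algorithm, using only a discrete logarithm oracle for $\mathbb F_q$, constructs an epimorphism $\pi$ from $G$ to the standard copy of $S$. It can evaluate $\pi$ and find preimages as SLPs in $X$.

For smaller $q$, the group $S$ has order polynomial in $d$ and can be enumerated.

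### Method

We use the adjoint module in the spirit of Cohen and Murray's algorithm for Lang's theorem [CM]. Both algorithms solve Frobenius-twisted equations to find what they call a *transformer*, carrying the given form to the standard one. As they do, we obtain split tori from random elements of a prescribed torus type. Their groups are split, their characteristic exceeds 3, and their twisted equations are linear. Our equations are nonlinear, and Section 2 shows how to solve them.

Several ideas are borrowed from other work. Finding the Lie algebra inside $V\otimes V^*$ is due to Ryba [Ry]. Solving for a torus parameter and then taking its logarithm comes from [CLO]. Adjoining the twist of an equation is used in [Bä1]. Lemma 5.1 is a Feit–Tits argument [FT], and the use of cohomology in place of Ree presentations is in the spirit of [GKKL].

The proofs use the classification of finite simple groups. The constants are very large, and we make no claim of practicality.

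### Conventions and cited algorithms

A Monte Carlo algorithm may err with small probability. A Las Vegas algorithm may report failure but never errs. We amplify each subroutine so that a union bound covers all calls, and stop any call that exceeds its time bound. Every element constructed in $\langle X\rangle$ carries an SLP. The logarithm oracle returns the least $n\ge0$ with $a^n=b$, or reports that none exists.

The following tasks take polynomial time.

- **(T1)** Sampling from $G$ within total variation distance $\varepsilon$ of uniform, with time polynomial also in $\log(1/\varepsilon)$ [B91]. Monte Carlo computation of normal closures and derived series [BCFLS]. In particular, one can test whether $g\in G$ lies in $\mathrm{Rad}(G)$, that is, has solvable normal closure.
- **(T2)** Given a superset of the primes dividing $|G|$, Monte Carlo computation of generators, modulo $\mathrm{Rad}(G)$, for each simple factor of the socle of $G/\mathrm{Rad}(G)$ [BB].
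- **(T3)** Las Vegas computation of a composition series of a module over a finite field [Ró].
- **(T4)** For permutation groups, computation of the order, composition factors, SLPs, and a presentation on the given generators with SLPs as relators [Se].
- **(T5)** For every finite simple group other than ${}^2G_2(q)$, writing down a presentation of polylogarithmic length on explicit generators of its standard copy [BGKLP, HS, BrB2]. The factoring oracle supplies primitive field elements.
- **(T6)** If $G$ has no composition factor in $\mathcal E$, Las Vegas construction of a composition tree, using number theory oracles [HLO]. This gives $|G|$, a constructive membership test, and a composition series with effective isomorphisms between its factors and their standard copies.

## 2. Inverting twisted polynomial maps

Fix a prime $p$, and let $K=\mathbb F_q$ have characteristic $p$. We treat two cases together.

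In the *ordinary case*, put $\nu=1$ and $\mathcal A=K[x_1,\dots,x_n]$. For $P\in\mathcal A$ and $a\in K^n$, put $P[a]=P(a)$ and $\widehat P=(P)$.

In the *twisted case*, $q=p^{2m+1}$. Put $\nu=2$, $\theta=p^{m+1}$, and
$$
\mathcal A=K[x_1,\dots,x_n,y_1,\dots,y_n],\qquad P[a]=P(a,a^\theta).
$$
Define a ring endomorphism $\sigma$ of $\mathcal A$ by $c\mapsto c^\theta$ on $K$, $x_i\mapsto y_i$ and $y_i\mapsto x_i^p$. Then
$$
\sigma^2P=P^p,\qquad (\sigma P)[a]=P[a]^\theta .
$$
Put $\widehat P=(P,\sigma P)$. In both cases, $P[a]$ determines $\widehat P[a]$.

**Theorem 3.** Fix $p,n,N,D$. Let $P_0\ne0,P_1,\dots,P_N\in\mathcal A$ have degree at most $D$, and define
$$
f(a)=\bigl(P_1[a]/P_0[a],\dots,P_N[a]/P_0[a]\bigr)\quad\text{on }\mathcal D=\{a\in K^n:P_0[a]\ne0\}.
$$
There is a randomized algorithm which, given the $P_i$, $b\in K^N$ and $\varepsilon>0$, runs in time polynomial in $\log q$ and $1/\varepsilon$, and either returns a preimage of $b$ or fails. If $b=f(a)$ with $a$ uniform in $\mathcal D$, it fails with probability at most $\varepsilon$.

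We call such an $f$ a *bounded map*. In this section, constants depend only on $p,n,N,D$.

**Lemma 2.1.** If $0\ne P\in\mathcal A$ has degree at most $E$, then $P[a]=0$ for at most a fraction $E\sqrt{p/q}$ of the points $a\in K^n$.

*Proof.* The ordinary case is the Schwartz–Zippel lemma. In the twisted case we may assume $E<\theta$. Substituting $y_i=x_i^\theta$ then sends distinct monomials of $P$ to distinct monomials. Apply Schwartz–Zippel to the result, which is nonzero and has degree at most $E\theta$. ∎

**Lemma 2.2.** For any $Q_1,\dots,Q_j\in\mathcal A$, the transcendence degree $\delta$ of $L=K(\widehat Q_1,\dots,\widehat Q_j)$ over $K$ is divisible by $\nu$.

*Proof.* In the twisted case, $\sigma$ is injective, so it extends to the fraction field, and $\sigma L\subseteq L$. Since $K$ is perfect,
$$
p^\delta=[L:L^p]=[L:\sigma L]\,[\sigma L:\sigma^2L]=[L:\sigma L]^2 .\qquad ∎
$$

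**Lemma 2.3.** Let $w_1,\dots,w_{\nu n},v\in\mathcal A$ have bounded degree. Linear algebra finds a nonzero polynomial $A$ over $K$, of bounded degree, with $A(w,v)=0$.

Suppose also that the $w_i$ are algebraically independent. Then $A(w,t)\ne0$ in $\mathcal A[t]$. If $v$ is algebraic over $K(w_1,\dots,w_e)$, we may choose $A$ not to involve the other $w_i$.

*Proof.* There are $\Theta(E^{\nu n+1})$ monomials of degree at most $E$ in $w,v$. They lie in a subspace of $\mathcal A$ of dimension $O(E^{\nu n})$, so they are dependent for some bounded $E$. Algebraic independence gives $A(w,t)\ne0$.

For the last assertion, expand $A$ in the variables corresponding to $w_{e+1},\dots,w_{\nu n}$. These elements are algebraically independent over $K(w_1,\dots,w_e,v)$. Hence every coefficient vanishes at $(w_1,\dots,w_e,v)$. Take a nonzero coefficient. ∎

*Proof of Theorem 3.* If $q=O(\varepsilon^{-2})$, search exhaustively. So assume that $q\varepsilon^2$ is large. Suppose first that $P_0=1$.

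**Choice of coordinates.** Run through $P_1,\dots,P_N,x_1,\dots,x_n$ in this order. Keep a term $Q$ if adjoining $\widehat Q$ increases the transcendence degree of the field generated by the tuples kept so far. By Lemma 2.2, every increase is exactly $\nu$.

Let the terms kept be $P_i$ ($i\in I$) and $x_j$ ($j\in J$). Their tuples form a transcendence basis $w$ of the fraction field of $\mathcal A$, so
$$
|I|+|J|=n .
$$
Moreover, every $P_i$ is algebraic over the field generated by $\widehat P_I=(\widehat P_i)_{i\in I}$. Lemma 2.3 gives relations of bounded degree
$$
A_j(w,x_j)=0\quad(1\le j\le n),\qquad B_i(\widehat P_I,P_i)=0\quad(1\le i\le N).
$$

**The algorithm.** Try all of the boundedly many pairs $(I,J)$ with $|I|+|J|=n$, computing the $A_j$ for each. We analyse only the pair above.

One *trial* chooses $c\in K^J$ uniformly. The conditions $f(a)=b$ and $a_J=c$ prescribe a value $\omega$ for $w[a]$. If all the polynomials $A_j(\omega,t)$ are nonzero, find their roots in $K$. This gives a bounded list of candidates for $a$. Return one satisfying $f(a)=b$, if there is one.

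**Analysis.** Choose one nonzero coefficient in $\mathcal A$ from each $A_j(w,t)$ and each $B_i(\widehat P_I,t)$. Let $Q$ be their product, and put $\Omega=\{a:Q[a]\ne0\}$. By Lemma 2.1, $\Omega$ has density at least $1-\varepsilon/3$. Put $\Omega_b=\Omega\cap f^{-1}(b)$. For some constant $\kappa$, two estimates hold.

1. Every $a\in\Omega_b$ is on the list for $c=a_J$, and lists have length at most $\kappa$. So a trial succeeds with probability at least $|\Omega_b|/(\kappa q^{|J|})$.
2. On $\Omega$, the relations $B_i$ leave at most $\kappa$ values of $f(a)$ for each value of $f(a)_I$. So $|f(\Omega)|\le\kappa q^{|I|}$.

Put $\eta=\varepsilon/(3\kappa)$. By (2), at most $\kappa\eta q^n=\varepsilon q^n/3$ points of $\Omega$ lie in sets $\Omega_b$ of size less than $\eta q^{|J|}$. For all other points of $\Omega$, (1) shows that a trial succeeds with probability at least $\eta/\kappa$. Hence $O(\varepsilon^{-1}\log(3/\varepsilon))$ trials make the total failure probability at most $\varepsilon$.

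**Denominators.** In general, apply the polynomial case, with error $\varepsilon/2$, to
$$
f^*(a,u)=(uP_0[a],\dots,uP_N[a])
$$
at the point $(t,tb)$, where $t\in K^\times$ is uniform. Any preimage yields a preimage of $b$ under $f$. If $b=f(a)$ with $a$ uniform in $\mathcal D$, this point is the image of a uniform element of $\mathcal D\times K^\times$. That set has density at least $1/2$ in $K^{n+1}$, so the failure probability is at most $\varepsilon$. ∎

## 3. The standard copies

Let $S\in\mathcal E$ have parameter $q>q_0$ and characteristic $p$, and put $K=\mathbb F_q$. Write $S=\mathbf G^F$, with $\mathbf G$ simply connected and $F$ a Steinberg endomorphism.

Let $M$ be the irreducible $\mathbf G$-module whose highest weight is the highest short root (the highest root, for $D_4$). Fix a weight basis of $M$ over $\mathbb F_p$. This identifies $S$ with an absolutely irreducible subgroup of $\mathrm{SL}_{d_0}(k)$, its *standard copy*. The integer $s$ in the table is used in Lemma 3.2.

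| $S$ | $\mathbf G$ | $d_0$ | $k$ | $s$ | case of §2 |
|---|---|---|---|---|---|
| ${}^2B_2(q)$ | $B_2$ | 4 | $K$ | $1$ | twisted |
| ${}^2G_2(q)$ | $G_2$ | 7 | $K$ | $1$ | twisted |
| ${}^2F_4(q)$ | $F_4$ | 26 | $K$ | $q+1$ | twisted |
| ${}^3D_4(q)$ | $D_4$ | 26 | $\mathbb F_{q^3}$ | $q^3+1$ | ordinary |

In the last row we identify $k$ with $K^3$. Multiplication, inversion and $t\mapsto t^q$ on $k$ are then bounded maps.

We use the following known facts.

- **(S1)** $|S|<q^{28}$, and $S$ has trivial Schur multiplier. Also $\mathrm{Aut}(S)=S\rtimes\Gamma$, where $\Gamma=\mathrm{Gal}(k/\mathbb F_p)$ acts on matrix entries [GLS].
- **(S2)** Every nontrivial representation of $S$ in characteristic other than $p$ has degree greater than $q$ [LaS]. Hence $S$ has no proper subgroup of index at most $q$.
- **(S3)** Two uniform elements generate $S$ with probability tending to 1 as $q\to\infty$ [LiS].
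- **(S4)** For $1\ne z\in S$ and $1\ne\chi\in\mathrm{Irr}(S)$, we have $|\chi(z)|/\chi(1)=O(q^{-1/4})$. This is a weak form of Gluck's bound [Gl].
- **(S5)** There is an explicit injective bounded map $\beta:\mathcal D\to S$ whose image has density $1-O(1/q)$.

The map in (S5) parametrizes the big Bruhat cell $U^-HU$, where $B=UH$ is the standard Borel subgroup of $S$. By [Ca, Chapter 13], each of the three factors is parametrized bijectively by a bounded product of elements $x_\alpha(\cdot)$ or $h_\alpha(\cdot)$. Their arguments are polynomials of bounded degree in the parameters and their twists. Where the formulas use the inverse of the automorphism $\theta$, replace the parameter $t$ by $t^\theta$. On $M$, the matrices $x_\alpha(t)$ and $h_\alpha(t)$ have fixed Laurent polynomial entries, so $\beta$ is bounded. The density follows from the formulas for $|S|$.

Letting the root parameters run through an $\mathbb F_p$-basis also gives a generating set of $S$ of size $O(\log q)$.

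**Lemma 3.1.** If $W$ is a nontrivial irreducible $\overline KS$-module, then some composition factor of $W\otimes W^*$ is a twist of $M$ by an automorphism of $S$.

*Proof.* By Steinberg's theorems [St], $W$ is the restriction of $\bigotimes_i L(\lambda_i)^{[i]}$. Here the $\lambda_i$ are $p$-restricted, and $[i]$ denotes the $i$th Frobenius twist. Choose $j$ with $\lambda_j\ne0$. Taking the identity in the other tensor factors embeds $\mathrm{End}(L(\lambda_j))^{[j]}$ in $W\otimes W^*$.

By Curtis's theorem [Ja, II.3.15], $\mathfrak g=\mathrm{Lie}(\mathbf G)$ acts irreducibly on $L(\lambda_j)$. Its image in $\mathrm{End}(L(\lambda_j))$ is therefore not scalar. By Schur's lemma, $\mathbf G$ acts nontrivially on this image. As $\mathbf G$ is perfect, the image has a nontrivial composition factor.

The highest weight of that factor is a weight of $\mathfrak g$, so it is the highest short root or the highest long root. The first gives $M$. In types $B_2$, $G_2$ and $F_4$, the second gives the pullback of $M$ along the special isogeny. Both the special isogeny and the Frobenius map restrict to automorphisms of $S$. ∎

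**Lemma 3.2.** There is an explicit injective homomorphism $h:K^\times\to S$, which is a bounded map with diagonal values, with the following property. For a fraction $\Omega(1/\log q)$ of the elements $x\in S$, the group $\langle x^s\rangle$ is conjugate in $S$ to $Z=h(K^\times)$.

*Proof.* We define $h$ and an $F$-stable Levi subgroup $\mathbf L$, using Bourbaki's numbering and the fundamental coweights $\omega_i^\vee$.

- For ${}^2B_2$ and ${}^2G_2$, put $h(\lambda)=h_a(\lambda)h_b(\lambda^\theta)$, where $a$ is the short and $b$ the long simple root. Then $Z=H$. Let $\mathbf L$ be the standard maximal torus.
- For ${}^2F_4$, put $h(\lambda)=\omega_3^\vee(\lambda)\,\omega_2^\vee(\lambda^\theta)$. Let $\mathbf L$ have simple roots $\alpha_1,\alpha_4$.
- For ${}^3D_4$, put $h(\lambda)=\omega_2^\vee(\lambda)$. Let $\mathbf L$ have simple roots $\alpha_1,\alpha_3,\alpha_4$.

A root takes the value $\lambda^{i+j\theta}$ at $h(\lambda)$ (or $\lambda^i$, for ${}^3D_4$). The integers $i,j$ are bounded, and they all vanish exactly for the roots of $\mathbf L$. For large $q$, the exponent of any other root is nonzero modulo $q-1$. Centralizers of semisimple elements in $\mathbf G$ are connected, so $C_{\mathbf G}(Z)=\mathbf L$.

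In the last two cases, $[\mathbf L,\mathbf L]^F$ is $\mathrm{SL}_2(q)$ or $\mathrm{SL}_2(q^3)$. Choose an element $y$ of order $s$ in it. It is regular in every $\mathrm{SL}_2$ factor of $\mathbf L$. In the first case, put $y=1$.

Since $\gcd(s,q-1)=1$, the group $T=Z\times\langle y\rangle$ is cyclic. Its centralizer in $\mathbf G$ is an $F$-stable maximal torus $\mathbf T$. In the three cases, $|\mathbf T^F|$ is at most $q-1$, $(\sqrt q+1)^4$ and $(q+1)^4$ respectively, so it is $O(|T|)$. As $N_S(T)$ normalizes $\mathbf T$ and the Weyl group is bounded, $|N_S(T)|=O(|T|)$.

Thus a fraction $\varphi(|T|)/|N_S(T)|=\Omega(1/\log q)$ of the elements of $S$ generate a conjugate of $T$. All of these have the required property. ∎

**Lemma 3.3.** Put $r=116$. For $g_1,\dots,g_r\in S$, let $\mu$ be the distribution of $z_1^{g_1}\cdots z_r^{g_r}$, where the $z_i$ are independent and uniform in $Z$. If the $g_i$ are independent and uniform, the expected total variation distance from $\mu$ to uniform is $O(q^{-1/2})$.

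*Proof.* Fix a unitary irreducible representation with character $\chi\ne1$. Let $\Pi_i$ be the orthogonal projection onto the fixed space of $Z^{g_i}$. The Fourier transform of $\mu$ is $\Pi_1\cdots\Pi_r$. By Schur's lemma and (S4), $\mathbb E\,\Pi_i$ is the scalar
$$
\rho_\chi=\frac1{|Z|}\sum_{z\in Z}\frac{\chi(z)}{\chi(1)}=O(q^{-1/4}).
$$
Averaging over $g_1$, then $g_2$, and so on, gives
$$
\mathbb E\,\|\Pi_1\cdots\Pi_r\|_{\rm HS}^2=\mathbb E\,\mathrm{tr}(\Pi_r\cdots\Pi_2\Pi_1\Pi_2\cdots\Pi_r)=\chi(1)\rho_\chi^{\,r}.
$$
By Cauchy–Schwarz and Plancherel,
$$
\mathbb E\,\|\mu-\mathrm{unif}\|_1^2\le\sum_{\chi\ne1}\chi(1)^2\rho_\chi^{\,r}=O(q^{28}q^{-29}).\qquad ∎
$$

## 4. Transformers and straight-line programs

**Proposition 4.1.** Each task below has a randomized polynomial-time algorithm that succeeds with probability at least $1/2$ under the stated hypothesis. Any answer it returns is correct, even if the hypothesis is false.

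- **(a)** If a given $g\in\mathrm{GL}_{d_0}(k)$ lies in $S$, certify this.
- **(b)** If $Y\subseteq\mathrm{GL}_{d_0}(k)$ generates a conjugate of $S$, find a matrix $c$ with $Y^c\subseteq S$.
- **(c)** If $Y$ generates $S$ and $g\in S$, write $g$ as an SLP in $Y$, using discrete logarithms in $K$.

*Proof.* We use Theorem 3 with $\varepsilon=1/10$, and (T1) with sampling error at most $1/q$.

(a) Choose $a\in\mathcal D$ uniformly, and invert $\beta$ at $g\beta(a)$. If $g\in S$, then by (S5) the distribution of $g\beta(a)$ is within $O(1/q)$ of that of $\beta(a)$. A preimage $a'$ gives the certificate $g=\beta(a')\beta(a)^{-1}$.

(b) Consider the bounded map
$$
f(u,a_1,a_2)=\bigl(\beta(a_1)^u,\beta(a_2)^u\bigr)\quad\text{on }\mathrm{GL}_{d_0}(k)\times\mathcal D^2 .
$$
Choose random $y_1,y_2\in\langle Y\rangle$ and a uniform $v\in\mathrm{GL}_{d_0}(k)$. The pair $(y_1^v,y_2^v)$ is distributed within $O(1/q)$ of the value of $f$ at a uniform point. Invert $f$ at this pair.

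A preimage $(u,a_1,a_2)$ gives $c=vu^{-1}$ with $y_1^c,y_2^c\in S$. By (S3), $\langle y_1,y_2\rangle=\langle Y\rangle$ with probability $1-o(1)$, and then $Y^c\subseteq S$. Certify this inclusion by (a).

(c) Choose a random $x\in\langle Y\rangle$ and put $y=x^s$. By Lemma 3.2, with probability $\Omega(1/\log q)$ the group $\langle y\rangle$ is conjugate in $S$ to $Z$. Suppose that it is.

Write $h(\lambda)=\mathrm{diag}(\lambda^{e_j})$. Since $h$ is injective, we can find integers $c_j$ with $\sum c_je_j\equiv1\pmod{q-1}$. Diagonalize $y$. For each of the boundedly many orderings $(\xi_j)$ of its eigenvalues, test whether $\lambda_0=\prod\xi_j^{c_j}$ lies in $K$ and satisfies $h(\lambda_0)=\mathrm{diag}(\xi_j)$. Some ordering passes, and we obtain $u\in\mathrm{GL}_{d_0}(k)$ with $y=h(\lambda_0)^u$. As $y$ has order $q-1$, the element $\lambda_0$ generates $K^\times$.

Now choose random $g_0,\dots,g_r\in\langle Y\rangle$, and form the bounded map
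$$
f(\lambda_1,\dots,\lambda_r)=h(\lambda_1)^{ug_1}\cdots h(\lambda_r)^{ug_r}.
$$
The element $gg_0$ is nearly uniform and independent of $f$. By Lemma 3.3 and Theorem 3, we find a preimage of $gg_0$ with probability at least $9/10-o(1)$. The oracle gives integers $n_i$ with $\lambda_i=\lambda_0^{n_i}$. Then
$$
g=(y^{n_1})^{g_1}\cdots(y^{n_r})^{g_r}g_0^{-1}.
$$
This gives an SLP in $Y$, which we check by evaluation. Repeat the whole procedure $O(\log q)$ times. ∎

## 5. Arbitrary representations

**Lemma 5.1.** Under the hypotheses of Theorem 2, $\ell=p$ and $\mathrm{Rad}(G)$ is a $p$-group.

*Proof.* Every proper normal subgroup $N$ of $G$ lies in $\mathrm{Rad}(G)$. Otherwise $N\,\mathrm{Rad}(G)=G$, and $G/N$ would be both solvable and perfect. So every nontrivial quotient of $G$ maps onto $S$.

We claim that $G$ acts trivially on every set of size at most $d^2$. If not, choose a subgroup of $\mathrm{Sym}(d^2)$ of least order that maps onto $S$. The stabilizer of a moved point maps onto a proper subgroup of $S$ of index at most $d^2<q$. This contradicts (S2).

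Let $\bar G$ be the image of $G$ on a nontrivial composition factor $W$ of $\overline{\mathbb F}_\ell^{\,d}$. Such a factor exists because $G$ is not unipotent. The weight spaces of an abelian normal subgroup of $\bar G$ are permuted transitively. By the claim there is only one, so the subgroup is scalar.

Suppose that $\bar G$ has a nonscalar solvable normal subgroup, and choose a minimal one, $N$. Then $N'$ and $Z(N)$ are scalar. Coset representatives of $Z(N)$ in $N$ are eigenvectors for the conjugation action of $N$ on $\mathrm{End}(W)$, with distinct characters. Hence $|N/Z(N)|\le d^2$, and the claim shows that $\bar G$ centralizes $N/Z(N)$. For $x\in N$, the map $g\mapsto[x,g]$ is therefore a homomorphism from $\bar G$ to the scalars. It is trivial because $\bar G$ is perfect. So $N$ is scalar, a contradiction.

Thus $\bar G$ is a perfect central extension of $S$, and $\bar G\cong S$ by (S1). Since $\dim W<q$, (S2) gives $\ell=p$. Finally, $\mathrm{Rad}(G)$ acts trivially on every composition factor, so it is unipotent. ∎

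*Proof of Theorem 2.* Put $V=k^d$. By Lemmas 5.1 and 3.1, a twist of $M$ occurs as a composition factor of $(V\otimes V^*)\otimes\bar k$. This twist is absolutely irreducible and defined over $k$, so it already occurs in $V\otimes V^*$. The image of $G$ on that factor is a $\mathrm{GL}_{d_0}(k)$-conjugate of $S$.

Compute a composition series of $V\otimes V^*$ by (T3). For each factor $\rho$ of dimension $d_0$, apply Proposition 4.1(b) to $\rho(X)$. If it returns $c$, then $\pi(g)=\rho(g)^c$ defines a homomorphism $G\to S$, which we can evaluate by linear algebra. Certify surjectivity by writing a fixed generating set of $S$ as SLPs in $\pi(X)$, using Proposition 4.1(c). For the right factor, all these steps succeed with high probability. Proposition 4.1(c) also supplies preimages. ∎

Any map returned by this algorithm is an epimorphism, whether or not $G$ satisfies the hypotheses. If it does, then $\ker\pi=\mathrm{Rad}(G)$.

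**Lemma 5.2.** In the setting of Theorem 2, let $g\in\mathrm{GL}_d(\mathbb F_p)$ normalize $G$. In Las Vegas polynomial time we can find the unique $(\gamma,c)\in\Gamma\times S$ such that
$$
\pi(x^g)=\gamma(\pi(x))^c\qquad(x\in X).\tag{1}
$$

*Proof.* The pair exists and is unique by (S1). For each $\gamma$, solve the linear system $c\,\pi(x^g)=\gamma(\pi(x))\,c$. By absolute irreducibility, its solution space has dimension at most one. So at most $d_0$ solutions have determinant one. Apply Proposition 4.1(a) to each. ∎

For any epimorphism $\pi$, equation (1) extends from $X$ to all of $G$. It therefore certifies that $g$ preserves $\ker\pi$ and induces the stated automorphism.

## 6. Certifying membership in any matrix group

**Proposition 6.1.** Given any $X\subseteq\mathrm{GL}_d(\mathbb F_\ell)$ and $g\in G=\langle X\rangle$, we can find an SLP for $g$ in Las Vegas polynomial time with number theory oracles.

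*Proof.* The final SLP can be checked by evaluation, so the intermediate steps may be Monte Carlo. Put $R=\mathrm{Rad}(G)$ and $q_1=\max(q_0,d^2)$.

Factor $|\mathrm{GL}_d(\mathbb F_\ell)|$, and use (T2) to find the simple factors $T_1,\dots,T_t$ of the socle of $G/R$. Call $T_i$ *small* if $|T_i|\le q_1^{28}$, and *large* otherwise. Since (T1) tests equality modulo $R$, we can identify and enumerate the small factors. We now define three homomorphisms.

**The map $\psi_1$.** Let $\Delta$ consist of the large factors and the nonidentity elements of the small factors. This set has polynomial size. Let $\psi_1:G\to\mathrm{Sym}(\Delta)$ be the conjugation action, with kernel $N_1$. We can evaluate $\psi_1$, since $T_i^g=T_j$ exactly when $T_i^g$ and $T_j$ do not commute.

**The map $\psi_2$.** For large $T_i$, let $G_i$ be the last term of the derived series of its preimage in $G$. To compute it, take the normal closure in $N_1$ of the lifted generators of $T_i$, and then the last term of its derived series. This is correct because the preimage is solvable modulo that normal closure. The groups $G_i$ are perfect, are permuted by $G$, and satisfy $G_i/\mathrm{Rad}(G_i)\cong T_i$.

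Run the algorithm of Theorem 2 on $G_i$ for every $S\in\mathcal E$ of characteristic $\ell$ with $q>q_1$ and $|S|\le\ell^{d^2}$. There are polynomially many candidates, and a large factor in $\mathcal E$ must be one of them. We thus find the set $I$ of indices of large factors in $\mathcal E$, together with epimorphisms $\pi_i:G_i\to S_i$ for $i\in I$.

Lemma 5.2 computes the action of $N_1$ on each $S_i$. Its field automorphism parts define
$$
\psi_2:N_1\to\prod_{i\in I}\Gamma_i .
$$
Let $N_2$ be the kernel. The target is a permutation group of polynomial degree.

**The map $\psi_3$.** The group $N_2$ acts on each $S_i$ by inner automorphisms, which gives
$$
\psi_3:N_2\to\prod_{i\in I}S_i .
$$
Let $N_3$ be the kernel. For $i\in I$, we have $G_i\le N_2$, and $\psi_3$ restricts on $G_i$ to $\pi_i$ in coordinate $i$.

**Preimages and kernels.** We can find preimages as SLPs for $\psi_1$ and $\psi_2$ by (T4), and for $\psi_3$ by Theorem 2. This lets us generate the kernels in turn. Take $x$ uniform in the domain of $\psi_j$, and compute a preimage $y$ of $\psi_j(x)$ using fresh random bits. Then $xy^{-1}$ is uniform in $N_j$. Polynomially many nearly uniform samples generate $N_j$ with high probability.

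**The last kernel.** The socle of $G/R$ has trivial centralizer. Hence $N_3/R$ embeds in $\prod\mathrm{Aut}(T_j)$, taken over the large $T_j$ with $j\notin I$, and it contains all these $T_j$. Outer automorphism groups of finite simple groups are solvable. So $N_3$ has no composition factor in $\mathcal E$, and (T6) applies to it.

Finally, divide $g$ successively by preimages under $\psi_1,\psi_2,\psi_3$. The result lies in $N_3$, where (T6) gives an SLP. ∎

We can now compute **normal closures without error**. Compute a candidate by (T1), generated by the given elements and products of their conjugates. Then certify by Proposition 6.1 that it is normal. It follows that derived series, and membership of elements of $G$ in $\mathrm{Rad}(G)$, are also computable in Las Vegas polynomial time.

## 7. Removing all error

We must certify that the kernels have been generated completely. For Ree groups, the next lemma replaces a presentation.

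Let $S={}^2G_2(q)$. It acts 2-transitively on the $q^3+1$ cosets of $B$, with two-point stabilizer $H$ of order $q-1$. Let $C$ be the centralizer of the involution $z\in H$. Then $C\cong\langle z\rangle\times\mathrm{PSL}_2(q)$, and $C$ acts on the cosets of $B\cap C$ as $\mathrm{PSL}_2(q)$ acts on the projective line. Since $B$ is maximal, $S=\langle B,C\rangle$. See [Kl] for these facts.

These subgroups have explicit generators. We have $B=UH$ and $B\cap C=C_U(z)H$, and $C$ is generated by $B\cap C$ and the Weyl involution.

**Lemma 7.1.** Let $\widetilde G\to S={}^2G_2(q)$ be an epimorphism whose kernel $A$ is a 3-group of order less than $3^q$. Suppose that $\widetilde G=\langle\widetilde B,\widetilde C\rangle$, where $\widetilde B$ and $\widetilde C$ map isomorphically onto $B$ and $C$, and $\widetilde B\cap\widetilde C$ maps onto $B\cap C$. Then $A=1$.

*Proof.* Suppose not. Passing to a quotient, we may assume that $A$ is a minimal normal subgroup. It is then an $\mathbb F_3S$-module of dimension less than $q$. The extension splits over $B$, whose index is prime to 3, so it splits by Gaschütz's theorem.

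For $g\notin B$, the group $B\cap B^g$ has order prime to 3. By the double coset formula, corestriction to $S$ followed by restriction is therefore the identity on $H^1(B,A)$. So every class in $H^1(B,A)$ extends to $S$. Coboundaries extend too, so every cocycle $B\to A$ extends. Thus some complement $\widetilde S$ to $A$ contains $\widetilde B$.

Relative to $\widetilde S$, the subgroup $\widetilde C$ is the graph of a cocycle $\zeta:C\to A$ that vanishes on $B\cap C$. The index $q+1$ of $B\cap C$ in $C$ is prime to 3, so $\zeta$ is a coboundary. Write $\zeta(c)=a^c-a$. Then $a$ is fixed by $B\cap C$.

The $C$-module generated by $a$ is therefore a quotient of the permutation module on the projective line. That module is $\mathbb F_3\oplus\mathrm{St}$, where the Steinberg module $\mathrm{St}$ is irreducible of dimension $q$. Since $\dim A<q$, the vector $a$ is fixed by $C$. Hence $\zeta=0$ and $\widetilde C\le\widetilde S$. This gives $\widetilde G=\widetilde S$, a contradiction. ∎

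**Lemma 7.2.** Let $\pi:G\to S$ be an epimorphism returned by the algorithm of Theorem 2, with $G\le\mathrm{GL}_d(\mathbb F_p)$ and $q>\max(q_0,d^2)$. A polynomial-time algorithm with number theory oracles either fails or returns generators of $\ker\pi$. If $G$ satisfies the hypotheses of Theorem 2, it succeeds with high probability.

*Proof.* Suppose first that $S$ is not of type ${}^2G_2$. Lift the generators of a presentation (T5) to $G$. For each $x\in X$, use Proposition 4.1(c) to find an element $y_x$ of the group generated by the lifts with $\pi(y_x)=\pi(x)$. The kernel is the normal closure of the relator values and the elements $xy_x^{-1}$.

Now let $S={}^2G_2(q)$.

**Step 1: certify that $\ker\pi$ is a 3-group.** Regard $M^{[0]},\dots,M^{[2m]}$ as $kG$-modules through $\pi$. For each composition factor $W$ of $k^d$, repeat the following until $W$ is trivial. Use (T3) to find $j$ and a composition factor $W'$ of $W\otimes M^{[j]}$ such that

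- $\dim W'<\dim W$, and
- $W$ is a composition factor of $W'\otimes M^{[j]}$.

Replace $W$ by $W'$, or fail if there is no such pair. Isomorphism of irreducible modules is tested by linear algebra.

If every such descent reaches the trivial module, backward induction shows that $\ker\pi$ acts trivially on every composition factor of $k^d$. It is then a 3-group.

Under the hypotheses of Theorem 2, a suitable pair always exists. Indeed, by Lemma 5.1 every module $W$ encountered is an irreducible $S$-module. By [St], it has the form $\bigotimes_{j=0}^{2m}L(a_j\omega)^{[j]}$ with $a_j\in\{0,1,2\}$, where $M=L(\omega)$, and all such products are irreducible. The module $M$ is self-dual, and $\dim L(2\omega)=27$ [Lü], so $\mathrm{Sym}^2M=k\oplus L(2\omega)$. Hence, for $a=1,2$, each of $L(a\omega)$ and $L((a-1)\omega)$ occurs in the tensor product of the other with $M$. Lowering any nonzero $a_j$ by one gives a suitable $W'$.

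**Step 2: certify a candidate kernel.** Let $J$ be the normal closure of polynomially many random elements of $\ker\pi$. With high probability, $J=\ker\pi$.

Choose generating sets of $B$ and $C$ that share a generating set of $B\cap C$, and lift each generator once to $G$. Let $B^*$ and $C^*$ be generated by $J$ and the respective lifts. By Step 1, the groups $J$, $B^*$ and $C^*$ have no composition factor in $\mathcal E$. Use (T6) to check that
$$
|B^*|=|J|\,|B|,\qquad |C^*|=|J|\,|C|.
$$
Use Proposition 6.1 to certify that $X\subseteq\langle B^*,C^*\rangle$. All three conditions hold if $J=\ker\pi$.

Conversely, suppose that they hold. Since $|\ker\pi|\le3^{d^2}<3^q$, Lemma 7.1 applies to $G/J$ and gives $J=\ker\pi$. ∎

*Proof of Theorem 1.* Run the construction of Section 6. It proposes subgroups $G_i$, representatives for the nonidentity elements of the small factors, permutations $\psi_1(x)$ for $x\in X$, and epimorphisms $\pi_i$ for $i\in I$. We check these data and recompute the kernels, reporting failure if any step fails.

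1. For $x\in X$, certify that $G_i^x\le G_j$ whenever $\psi_1(x)$ sends $i$ to $j$. Comparing orders around each cycle shows that these inclusions are equalities. Check that, modulo $R$, the $G_i$ are nonabelian and commute pairwise, so that they are distinct. Check that the listed representatives are distinct modulo $R$ and are permuted as claimed. Then $\psi_1$ is a homomorphism. Compute $N_1$ exactly as the normal closure of the relator values of a presentation (T4) of its image.

2. The group $N_1$ normalizes each $G_i$. Apply Lemma 5.2 to its generators. Equation (1) certifies its action on each $S_i$, so $\psi_2$ is a homomorphism. Compute $N_2$ exactly as in step 1.

3. For $i\in I$, certify that $G_i\le N_2$, and use Lemma 5.2 to check that $G_i$ acts trivially on $S_j$ for $j\ne i$. Then $\psi_3$ is onto. For each generator $x$ of $N_2$, find $y_x\in\prod_{i\in I}G_i$ with $\psi_3(y_x)=\psi_3(x)$. Compute the normal closure $N$ in $N_2$ of the elements $xy_x^{-1}$ and the groups $\ker\pi_i$, the latter given by Lemma 7.2. Then $N\le N_3$. Also $N_2/N$ is the product of the images of the normal subgroups $G_i$, so its order is at most $\prod_{i\in I}|S_i|$. Hence $N=N_3$.

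4. Run (T6) on $N_3$, and certify its hypothesis as follows. Require that none of the named factors lies in $\mathcal E$. For the $j$th factor, lift the generators of a presentation (T5) to a set $Y_j\subseteq N_3$. Put $L_0=1$ and $L_j=\langle Y_1,\dots,Y_j\rangle$. By Proposition 6.1, certify that $Y_j$ normalizes $L_{j-1}$, that its relator values lie in $L_{j-1}$, and that the last $L_j$ is $N_3$. Each $L_j/L_{j-1}$ is then trivial or the named simple group. So $N_3$ satisfies the hypothesis of (T6), and the output of (T6) is correct.

If the proposed data are correct, all steps succeed with high probability. Whenever they succeed,
$$
|G|=|\mathrm{im}\,\psi_1|\cdot|\mathrm{im}\,\psi_2|\cdot\prod_{i\in I}|S_i|\cdot|N_3|,
$$
and we know the composition factors of all four pieces.

To decide whether $g\in G$, compare $|\langle X,g\rangle|$ with $|G|$. If they agree, Proposition 6.1 supplies an SLP. ∎

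*Proof of the Corollary.* Shor's algorithms [Sh] implement both oracles in quantum polynomial time.

For the second assertion, a certificate consists of the random bits and oracle answers of a successful run of Theorem 1. Include the factorization of $|E^\times|$ for each field $E$ used in a logarithm query. Factorizations are checked by primality testing. They give the orders of field elements, so every logarithm answer, including "none", can be checked. A run with correct oracle answers never gives a wrong result. It therefore certifies the order, and either membership or non-membership. ∎
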